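\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}
\renewcommand{\P}{\operatorname{\mathsf P}}
\newcommand{\E}{\operatorname{\mathsf E}}
\newcommand{\R}{\mathbb R}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\de}{\delta}
\newcommand{\vt}{\vartheta}
\newcommand{\ve}{\varepsilon}
\newcommand{\te}{\tilde e}
\newcommand{\cG}{\mathcal G}
\newcommand{\cW}{\mathcal W}
\newcommand{\cL}{\mathcal L}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\dist}{\operatorname{dist}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{The exact rate of convergence to Chernoff's distribution for the maximum likelihood estimator under interval censoring}
\author{Claude}
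\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For interval censored data whose inspection times can be arbitrarily close together, Groeneboom and Wellner proposed a Chernoff approximation, with normalization $(n\ln n)^{1/3}$, to the distribution of the nonparametric maximum likelihood estimator (MLE) at a point. Simulations agree with it poorly, and no bound on its error seems to be available. We find the leading term of that error. Under H\"older conditions, the distribution function of the normalized MLE equals
$G(z)+\frac{\ln\ln n}{3\ln n}\,zG'(z)$ up to a uniformly smaller remainder, where $G$ is Chernoff's distribution function. The Kolmogorov distance is therefore of the exact order $\ln\ln n/\ln n$, with a constant that does not depend on the model. A nonuniform bound and a uniform rate $n^{-1/3}$ for the MLE are also obtained. The proof brackets the MLE, which has no explicit form, by means of two processes with conditionally independent increments.

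\medskip\noindent
\emph{AMS subject classifications:} 62G20, 62N01, 62E17, 60F05.\\
\emph{Keywords:} interval censoring, maximum likelihood estimators, Berry--Esseen bounds, Chernoff's distribution.
\end{abstract}

\tableofcontents

\section{Introduction}\label{intro}

A recent paper by Groeneboom \cite{G25} describes the situation for interval censored data in these words:
\begin{quote}
For the non-separated case there is a conjectured limit distribution [\dots]. Whether this conjecture holds is still unknown, but the present paper shows that for sample sizes 1000 and 10,000 this limit behavior is still not clearly seen.
\end{quote}
Here an event time, with distribution function (d.f.) $F_0$ and density $f_0$, is only known to lie between two consecutive inspection times. ``Non-separated'' means that the density $h$ of such pairs of times is positive on the diagonal. The conjecture, from \cite[Part~2, Section~5.2]{GW}, says that the nonparametric maximum likelihood estimator (MLE) $\hat F_n$ satisfies
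\begin{equation}\label{Zn}
Z_n:=\Big(\frac{h(t_0,t_0)\,n\ln n}{6f_0(t_0)^2}\Big)^{1/3}\big(\hat F_n(t_0)-F_0(t_0)\big)\ \overset{d}\longrightarrow\ Z,
\end{equation}
where $Z$ is the minimizer of $B(u)+u^2$ and $B$ is a standard two-sided Brownian motion. The d.f.\ $G$ of $Z$ is named after Chernoff.

The simulations raise a question that a limit theorem alone cannot answer: how far is the distribution of $Z_n$ from $G$? That question is the subject of this paper.

In \cite{GW}, the limit \eqref{Zn} was established for a ``toy'' estimator, obtained by one step of an iterative algorithm started at the unknown $F_0$. Birg\'e \cite{Bi} attained the rate $(n\ln n)^{-1/3}$ with a histogram-type estimator; see also \cite{GK}. For the MLE itself, Groeneboom \cite{G96} found the limit distribution in the separated case. In the non-separated case, Geskus and Groeneboom \cite{GG} proved the $L_2$ rate $n^{-1/3}(\ln n)^{1/6}$ and the asymptotic efficiency of smooth functionals. None of these results bounds the error of a distributional approximation. Berry--Esseen-type bounds for Chernoff limits were first obtained by Han and Kato \cite{HK}, for isotonic regression, where the error is $O(n^{-1/3})$ up to logarithmic factors. Their proof starts from an explicit max-min formula, which the MLE considered here does not have.

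We show that, uniformly in $z$,
\begin{equation}\label{expansion}
\P(Z_n\le z)=G(z)+\frac{\ln\ln n}{3\ln n}\,zG'(z)+O\Big(\frac{(\ln\ln n)^{11/12}}{\ln n}\Big).
\end{equation}
Thus the error is far larger than in isotonic regression, and both its order and its leading constant are determined. Relation \eqref{Zn} is not assumed; under our conditions it is contained in \eqref{expansion}.

The plan of the proof comes from Pinelis \cite{P}, who obtained optimal-order bounds for parametric MLEs. He bracketed the implicitly defined estimator between two explicit functions of sums of independent random vectors, applied a general Berry--Esseen bound to each of them, and treated a large-deviation remainder separately. In our problem the likelihood equation at one point involves the unknown estimator at all other points. However, it depends on those other values monotonically. So we may replace them by upper and lower bounds, and we construct such bounds from a second sample that is independent of the observations near $t_0$. The same monotonicity gives a maximum principle, which controls the remainder.

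Section~\ref{setting} contains the conditions and the notation. The brackets are built in Section~\ref{bracketing}. Section~\ref{general} gives a general bound for the infimum of a process with independent increments, and Section~\ref{appl} applies it to the brackets. The remainder is bounded in Section~\ref{remainder}. The main theorem is stated and discussed in Section~\ref{concl}.

\section{General setting}\label{setting}

Let $X$ have the d.f.\ $F_0$. Independently of $X$, let $\tau_1<\dots<\tau_K$ be random inspection times in a bounded interval $(\alpha,\beta)$. Their number $K\ge1$ may be random, as in \cite{SY}; the model of \cite{GW} has $K=2$. One observes the cell $I$, among $(-\infty,\tau_1],(\tau_1,\tau_2],\dots,(\tau_K,\infty)$, that contains $X$. Let $I_1,\dots,I_n$ be independent copies of $I$. An MLE is any d.f.\ $F=\hat F_n$ maximizing $\prod_iF(I_i)$, where $F$ also denotes the corresponding measure. For some $\gamma\in(0,1]$ we assume the following.
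\begin{enumerate}[(I)]
\item On $[\alpha,\beta]$, the function $F_0$ has a strictly positive $\gamma$-H\"older derivative $f_0$.
\item The times $\tau_1$ and $\tau_K$ have $\gamma$-H\"older densities $h_1$ and $h_2$, with $h_1+h_2>0$ on $[\alpha,\beta]$. The mean measure of the pairs $(\tau_j,\tau_{j+1})$, $j<K$, has a density $h$ that is $\gamma$-H\"older on $\{\alpha\le x\le y\le\beta\}$.
\item $t_0\in(\alpha,\beta)$ and $h(t_0,t_0)>0$.
\end{enumerate}
These conditions hold in the models simulated in \cite{G25}. They allow $F_0(\alpha)>0$ and $F_0(\beta)<1$.

The time change $x\mapsto F_0(x)$ preserves (I)--(III) and $Z_n$. So we assume that $X$ is uniform on $(0,1)$ and $[\alpha,\beta]\subseteq[0,1]$, and we write the extreme cells as $(0,\tau_1]$ and $(\tau_K,1]$. Any mass of $F$ outside $(\alpha,\beta)$ can be moved just inside, without changing the likelihood or the values of $F$ on a given compact subset of $(\alpha,\beta)$. So we also assume that $F$ is concentrated on $(\alpha,\beta)$. Put
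\[
e(x):=F(x)-x,\quad Q(v):=\inf\{x\colon F(x)\ge v\},\quad h_0:=h(t_0,t_0),\quad \Delta(x):=(x-\alpha)\wedge(\beta-x).
\]
Positive constants $C,c$ may depend on the model and may change from line to line. Until Section~\ref{concl}, $n$ is sufficiently large.

Extend $h$ symmetrically to $[\alpha,\beta]^2$, and by zero outside. Let $m(x,dy)$ be the measure with density $h(x,\cdot)$ on $(\alpha,\beta)$ and with masses $h_1(x)$ at $0$ and $h_2(x)$ at $1$. Let $N$ assign mass $1/n$ to each ordered pair $(x,y)$ such that $x\in(\alpha,\beta)$ and $x,y$ are the two endpoints of some $I_i$. Then
\[
\nu(dx,dy):=\E N(dx,dy)=|x-y|\,m(x,dy)\,dx.
\]
Each inspection time ends one cell and begins the next. Hence
\begin{equation}\label{balance}
h_1(x)-h_2(x)+\int\sign(x-y)\,h(x,y)\,dy=0,\qquad x\in[\alpha,\beta].
\end{equation}
In particular $h_1(\alpha)\ge h_2(\alpha)$, so that $h_1(\alpha)>0$. Likewise $h_2(\beta)>0$. Therefore
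\begin{equation}\label{k}
k(x):=\frac{h_1(x)}x+\frac{h_2(x)}{1-x}\asymp\frac1x+\frac1{1-x}.
\end{equation}

Call a pair $(x,y)$, or the corresponding interval, \emph{$\ell$-short} if both points are in $(\alpha,\beta)$ and $|x-y|\le\ell$. Otherwise call it \emph{$\ell$-long}. Let
\[
\la:=\ln n,\qquad\ka:=\ln\la,\qquad r:=n^{-1/3},\qquad q:=r\la^{50}.
\]
For an interval $J\subset(\alpha,\beta)$, define
\begin{align*}
S_\ell(J)&:=\int_{x\in J,\ \ell\text{-long}}\frac{dN}{F(x)-F(y)},&
Y_\ell(J)&:=\int_{x\in J,\ \ell\text{-long}}\frac{dN}{x-y},\\
H_\ell(J)&:=\int_{x\in J,\ \ell<|x-y|\le q}\frac{dN}{(x-y)^2},&
A_\ell(x)&:=\int_{\ell\text{-long}}\frac{m(x,dy)}{|x-y|}.
\end{align*}
Uniformly on compact subsets of $(\alpha,\beta)$, we have $A_\ell(x)=2h(x,x)\ln(1/\ell)+O(1)$. By \eqref{balance}, the density of $\E Y_\ell$ at $x$ is $O(\ell)$, and it is $O(\ell^{1+\gamma})$ if $\Delta(x)\ge\ell$. We shall often use the inequality
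\begin{equation}\label{elem}
\frac1{d+s}\le\frac1d+\frac{2s_0}{d^2}\qquad\text{if }\ d(d+s)>0,\quad s\ge-s_0,\quad |d|\ge2s_0\ge0,
\end{equation}
and its mirror image, with $d=x-y$ and $s=e(x)-e(y)$.

The likelihood enters only through the next lemma. Part (a) is the familiar characterization of the MLE \cite{T,GW}. Part (b) limits the influence of short intervals, for which $1/F(I_i)$ may be very large.

\begin{lemma}\label{KT}
For $s=Q(v)$ and $t\in(\alpha,\beta)$, consider the inequalities
\begin{equation}\label{kt}
S_\ell([s,t))\ge-\Gamma\quad\text{if }t>s,\qquad S_\ell([t,s))\le\Gamma\quad\text{if }t<s.
\end{equation}
\begin{enumerate}[(a)]
\item For almost all $v\in(0,1)$, they hold with $\Gamma=0$ whenever the interval in \eqref{kt} contains no endpoint of an $\ell$-short $I_i$.
\item Let $\mathcal V\subset(0,1)$ be an interval of length $\theta$, and let $U\subseteq(\alpha,\beta)$ be an interval containing $Q(\mathcal V)$. Let $j$ be the number of $\ell$-short $I_i$ that meet $Q(\mathcal V)$ and have an endpoint in $U$. Then, for some $v\in\mathcal V$, \eqref{kt} holds with $\Gamma=j/(n\theta)$ for all $t\in U$.
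\end{enumerate}
\end{lemma}

\begin{proof}
Let $D(t):=\frac1n\sum_i1\{t\in I_i\}/F(I_i)$. Differentiating the log-likelihood toward the point mass at $t$ gives $D(t)\le1$. Since $\int D\,dF=1$, we have $D(Q(v))=1$ for almost all $v$. Let $D_*$ be the part of $D$ due to the $\ell$-short intervals with an endpoint in $U$. For $s<t$ in $U$,
\[
S_\ell([s,t))=D(s)-D(t)-D_*(s)+D_*(t).
\]
This gives (a). For (b), note that $D_*\ge0$ and $\int_{\mathcal V}D_*(Q(v))\,dv\le j/n$. So $D_*(Q(v))\le j/(n\theta)$ on a subset of $\mathcal V$ of positive measure.
\end{proof}

We also need a standard deviation bound. If $g$ is a nonrandom bounded Borel function and $p\ge1$, then with probability at least $1-2e^{-p}$
\begin{equation}\label{dev}
\|g\|_*:=\sup_{J,J'}\Big|\int_{J\times J'}g\,d(N-\nu)\Big|\le C\Big(\sqrt{\frac{p\,\nu(g^2)}n}+\frac{p\|g\|_\infty}n\Big),
\end{equation}
the supremum being over intervals. Indeed, $N$ is a sum of two (restricted) empirical measures, and the functions $g1_{J\times J'}$ have envelope $|g|$ and are indexed by a VC class. The expected supremum is thus at most $C\sqrt{\nu(g^2)/n}$ by \cite[Theorem~2.14.1]{VW}, and Talagrand's inequality \cite{Bo} gives \eqref{dev}. For $g\ge0$ it follows that $N(g)\le C(\nu(g)+p\|g\|_\infty/n)$.

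In particular, let $U$ be a nonrandom interval in a fixed compact subset of $(\alpha,\beta)$, and let $(n\la)^{-1/3}\le\ell\le q$. Then with probability at least $1-Ce^{-p}$
\begin{equation}\label{three}
\begin{gathered}
\sup_{J\subseteq U}|Y_\ell(J)|\le C\Big(|U|\ell^{1+\gamma}+\sqrt{\frac{p\la|U|}n}+\frac p{n\ell}\Big),\qquad
H_\ell(U)\le C\Big(\ka|U|+\frac p{n\ell^2}\Big),\\
\#\{i\colon I_i\text{ is $\ell$-short and meets }U\}\le C\big(n(|U|+\ell)\ell^2+p\big).
\end{gathered}
\end{equation}

The local scales are
\begin{gather*}
\ell_0:=\ka^{5/12}(n\la)^{-1/3},\qquad A:=A_{\ell_0}(t_0),\qquad\de:=\Big(\frac4{nA}\Big)^{1/3},\\
T:=C_1\ka^{1/3},\qquad\vt:=T\de/10,\qquad\ell_1:=\ka^4\de,\qquad\zeta:=\de/\ka,
\end{gather*}
where $C_1$ is a sufficiently large constant. Then $\zeta\ll\de\ll\vt\ll\ell_0\ll\ell_1\ll r\ll q$, and
\begin{equation}\label{A}
A=\tfrac23h_0(\la+\ka)+O(\ln\ka),\qquad\frac1{n\de}\asymp\la\de^2,\qquad\frac{r^2}\la\asymp\la^{-4/3}\cdot\la\de^2.
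\end{equation}
Put $V_j:=[t_0-jq,t_0+jq]$. The \emph{good event} $\cG$ is the event that, for every maximizer $F$,
\begin{enumerate}[(G1)]
\item $|e|\le\vt$ on $V_4$;
\item $\big|S_q(J)-Y_q(J)+\int_JA_qe\big|\le C(|J|+r)r/\la$ for all intervals $J\subseteq V_4$;
\item $\big|\int_Je\big|\le\ell_1\de/\ka$ for all intervals $J\subseteq V_2$ of length $\ell_1$.
\end{enumerate}

\begin{proposition}\label{good}
$\P(\cG^c)\le C\la^{-2}$.
\end{proposition}

The proof is in Section~\ref{remainder}, which does not depend on Sections \ref{bracketing}--\ref{appl}. By \eqref{elem}, (G1) and (G2) imply that, for $J\subseteq V_3$ and $4\vt\le\ell\le q$,
\begin{equation}\label{crude}
\Big|S_\ell(J)-Y_\ell(J)+\int_JA_qe\Big|\le4\vt H_\ell(J)+C(|J|+r)r/\la.
\end{equation}

\section{Bracketing the MLE by two processes with conditionally independent increments}\label{bracketing}

\subsection{Bounds on the MLE that are independent of the local data}

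Let $W_y:=[y-T\de,y+T\de]$ and $W:=W_{t_0}$. Let $\pi$ be the law of $I$, and let $\cW$ be the set of intervals with an endpoint in $W$, so that $\pi(\cW)\le C\vt$. Take independent $I_i'\sim\pi$, $I_i''\sim\pi$ and $I_i'''\sim\pi(\cdot\mid\cW^c)$, and realize the sample as
\[
I_i:=\begin{cases}I_i''&\text{if }I_i''\in\cW,\\ I_i'&\text{if }I_i''\notin\cW,\ I_i'\notin\cW,\\ I_i'''&\text{otherwise.}\end{cases}
\]
The $I_i$ are independent with law $\pi$, and those among them that lie in $\cW$ are independent of the sample $I'=(I_i')$. On the event $\{I_i\ne I_i'\}$, the laws of $I_i$ and $I_i'$ are both dominated by
\begin{equation}\label{dom}
\pi|_{\cW}+\pi(\cW)\,\pi.
\end{equation}
Objects computed from $I'$ will carry a prime. Call $y$ \emph{regular} if $2\ell_1\le|y-t_0|\le2q$ and no $\ell_1$-short $I_i'$ has an endpoint in $W_y$. Define
\[
\psi_\pm(y):=\begin{cases}e'(y\pm\zeta)\pm2\zeta&\text{if $\cG'$ occurs and $y$ is regular},\\ \pm\vt&\text{otherwise.}\end{cases}
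\]
These functions depend only on $I'$, and $|\psi_\pm|\le2\vt$. The use of such a substitute is in the spirit of the leave-one-out variables of \cite{CS}.

\begin{lemma}\label{stab}
With probability at least $1-C\la^{-2}$, the event $\cG$ occurs and $\psi_-\le e\le\psi_+$ on $V_2$.
\end{lemma}

\begin{proof}
Choose at most $\la^{51}$ nonrandom intervals $U\subset V_3$ of length $4T\de$, each at distance more than $\ell_1$ from $W$, such that every $W_y$ with $2\ell_1\le|y-t_0|\le2q$ lies in one of them. Outside an event of probability $C\la^{-2}$, the following hold for all these $U$.

First, $\cG\cap\cG'$ occurs, and $H_{\ell_1}(U)+H'_{\ell_1}(U)\le C(\ka\vt+\ka/(n\ell_1^2))$. This is \eqref{three} with $p=60\ka$.

Second, every $\ell_1$-short $I_i$ with an endpoint in $U$ equals $I_i'$. Indeed, by \eqref{dom} the expected total number of exceptions is at most $Cn\vt q\ell_1^2\le\la^{-2}$.

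Third, $|Y_{\ell_1}(J)-Y'_{\ell_1}(J)|\le C(\vt^2+\ka/(n\ell_1))$ for all $J\subseteq U$. To see this, for each $i$ with $I_i\ne I_i'$ add up the values $1/|x-x'|$ over the $\ell_1$-long pairs $(x,x')$ with $x\in U$ produced by $I_i$ and $I_i'$. For the other $i$, take $0$. The resulting variables are independent and lie in $[0,2/\ell_1]$. By \eqref{dom}, their means are at most $C\vt^2$. Their average dominates $|Y_{\ell_1}(J)-Y'_{\ell_1}(J)|$, and Bernstein's inequality applies.

Now suppose that $e(y)>\psi_+(y)$ for a regular $y$, that is, $F(y)>F'(y+\zeta)+\zeta$. Choose $v<F(y)$ and $v'>F'(y+\zeta)$ with $v-v'\ge\zeta$, such that Lemma~\ref{KT}(a) applies to $v$ and $F$, and to $v'$ and $F'$. Put $J:=[Q(v),Q'(v'))$. Then $[y,y+\zeta]\subseteq J$, and $J\subseteq W_y$ by (G1). Also $F-F'\ge\zeta$ on $J$.

Neither sample has an $\ell_1$-short interval with an endpoint in $J$. Hence $S_{\ell_1}(J)\ge0\ge S'_{\ell_1}(J)$. Subtracting the two instances of \eqref{crude} gives
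\[
c\la\zeta^2\le C\Big(\ka\vt^2+\frac\ka{n\ell_1}+\frac{\ka\vt}{n\ell_1^2}+\frac{r^2}\la\Big)\le C\la\de^2\ka^{-3},
\]
which is impossible because $\zeta^2=\de^2\ka^{-2}$. The lower bound follows by exchanging $F$ and $F'$. For nonregular $y$, use (G1).
\end{proof}

\subsection{The two processes}

For $|v-t_0|\le4\vt$ and $x\in W$, let
\[
g^v_\pm(x,y):=\begin{cases}0&\text{if }|x-y|\le\ell_0,\\ 1/(v-y-\psi_\pm(y))&\text{if }\ell_0<|x-y|\le q,\\ 1/(x-y)&\text{if }|x-y|>q.\end{cases}
\]
Define processes $\Lambda_\pm^v$ on $W$ by $\Lambda_\pm^v(t_0)=0$ and
\[
\Lambda^v_\pm(t)-\Lambda^v_\pm(s)=\int_{x\in[s,t)}g^v_\pm\,dN+\int_s^tA_q(x)(x-v)\,dx,\qquad s<t.
\]
Since $\ell_0\gg\vt$, the denominator $v-y-\psi_\pm(y)$ has the sign of $x-y$. On the event of Lemma~\ref{stab}, monotonicity and (G2) therefore give, for $s<t$ in $W$ and with $\ve:=Cr^2/\la$,
\begin{equation}\label{br}
\begin{aligned}
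S_{\ell_0}([s,t))&\le\Lambda^v_+(t)-\Lambda^v_+(s)+\ve&&\text{if }F\ge v\text{ on }[s,t),\\
S_{\ell_0}([s,t))&\ge\Lambda^v_-(t)-\Lambda^v_-(s)-\ve&&\text{if }F\le v\text{ on }[s,t).
\end{aligned}
\end{equation}

The total variation distance between the binomial law with parameters $n,\pi(\cW)$ and the Poisson law with the same mean is at most $\pi(\cW)$ \cite{BH}. So, at the cost of $C\vt$ in any probability determined by $I'$ and the observations in $\cW$, \emph{we regard the latter as a Poisson process with intensity $n\pi|_{\cW}$, independent of $I'$}. An $\ell_0$-long interval has at most one endpoint in $W$. Hence, given $I'$, each of the rescaled processes
\[
\xi(u):=\frac{n\de}2\,\Lambda^v_\pm(t_0+\de u),\qquad|u|\le T,
\]
has independent increments. Let $\Pi_u(dj)\,du$ be the intensity of its jumps, and let $\mu(u)$ be the derivative of its mean. Put $y_1:=\de/\ell_0\asymp\ka^{-5/12}$ and
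\[
\varsigma_\pm:=\frac{h_0}{A\de}\int_{\ell_0<|y-t_0|\le q}\frac{\psi_\pm(y)}{|y-t_0|}\,dy.
\]

\begin{lemma}\label{char}
Uniformly in $u$, $v$ and $I'$, with $z_\pm:=(v-t_0)/\de-\varsigma_\pm$:
\begin{enumerate}[(a)]
\item $\Pi_u(|j|>y_1)=0$, and $\Pi_u(|j|>y)\le C/(\la y^2)$ for all $y>0$;
\item $\mu(u)=2(u-z_\pm)+O(T^2y_1/\la)$ and $\int j^2\,\Pi_u(dj)=1+O(Ty_1/\la)$;
\item each of the sets $[-\la^{-2},0)$ and $(0,\la^{-2}]$ contributes at least $1/4$ to $\int j^2\,\Pi_u(dj)$.
\end{enumerate}
Moreover, $|\varsigma_\pm|\le CT\ka/\la$ and $\E|\varsigma_\pm|\le CT(\ln\ka)/\la$.
\end{lemma}

\begin{proof}
Write $x=t_0+\de u$, $d=x-y$ and $g=g^v_\pm$. Jumps of size $\de g/2$ occur with intensity $n\de|d|\,m(x,dy)$, and $|g|\le2/|d|$. Since $n\de^3=4/A$, this gives (a). The pairs with $|d|>q$ and a given sign of $d$ contribute $A^{-1}(h_0\ln(1/q)+O(1))\to1/2$ to the second moment, which gives (c).

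For $\ell_0<|d|\le q$,
\[
g|d|=\sign d+\frac{x-v+\psi_\pm(y)}{|d|}+O\Big(\frac{\vt^2}{d^2}\Big),\qquad g^2|d|=\frac1{|d|}+O\Big(\frac\vt{d^2}\Big).
\]
By the H\"older conditions, $A_{\ell_0}(x)=A+O(\la\vt^\gamma)$. So $\int j^2\,\Pi_u(dj)=A^{-1}\int g^2|d|\,m(x,dy)=1+O(\vt/(\ell_0\la))$. Using \eqref{balance} as well, we get
\begin{align*}
\frac{A\de}2\,\mu(u)&=\int g|d|\,m(x,dy)+A_q(x)(x-v)\\
&=A(x-v)+\int_{\ell_0<|d|\le q}\frac{\psi_\pm(y)h(x,y)}{|d|}\,dy+O\Big(\frac{\vt^2}{\ell_0}\Big).
\end{align*}
Replacing $x$ by $t_0$ and $h$ by $h_0$ in the last integral changes it by $O(\vt^2/\ell_0)$. This proves (b).

The first bound on $\varsigma_\pm$ holds because $\ln(q/\ell_0)\le C\ka$. For the second, we bound the mean absolute value of the integral defining $\varsigma_\pm$.
\begin{itemize}
\item The range $|y-t_0|<2\ell_1$ contributes $O(\vt\ln\ka)$.
\item For any other $y$, the probability that $y$ is not regular or $\cG'$ fails is at most $C(n\vt\ell_1^2+\la^{-2})\le C\ka^9/\la$. So on $\cG'$ we may replace $\psi_\pm(y)$ by $e'(y\pm\zeta)\pm2\zeta$ throughout, and discard $(\cG')^c$, at a mean cost of $O(\vt)$.
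\item The term $2\zeta$ contributes $O(\zeta\ka)=O(\de)$.
\item For the term $e'(y\pm\zeta)$, split the range into blocks of length $\ell_1$. By (G3) and (G1) for $I'$, the $j$th block on either side contributes $O(\de/(j\ka)+\vt/j^2)$. An incomplete last block contributes $O(\vt)$. The sum over $j\le q/\ell_1$ is $O(\vt)$.
\end{itemize}
The total is $O(\vt\ln\ka)$, as claimed.
\end{proof}

\subsection{The bracket}

Let
\[
\Xi^a_\pm:=\inf_{t\in W,\,t\ge t_0}\Lambda^a_\pm(t)-\inf_{t\in W,\,t\le t_0}\Lambda^a_\pm(t).
\]

\begin{proposition}\label{bracket}
Let $|a-t_0|\le3\vt$. Outside an event of probability at most $C\ka^{11/12}/\la$,
\[
F(t_0)>a\ \Longrightarrow\ \Xi^a_+\ge-\ve,\qquad\qquad F(t_0)<a\ \Longrightarrow\ \Xi^a_-\le\ve.
\]
\end{proposition}

\begin{proof}
We work on the event of Lemma~\ref{stab}. Let $\mathcal N$ be the number of $\ell_0$-short $I_i$ with an endpoint in $W$. The event $\{\mathcal N\ge1\}$ is too likely to be discarded, since $\E\mathcal N\asymp n\vt\ell_0^2\asymp\ka^{7/6}/\la$. We shall therefore localize further when it occurs.

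Put $\varrho:=\ka^{1/12}\de$. Let $\mathcal H$ be the event that
\begin{equation}\label{H}
\Big|\Lambda^v_\pm(t)-\Lambda^v_\pm(a)-\frac A2(t-a)^2\Big|\le\frac A{10}\big((t-a)^2\vee\varrho^2\big)
\end{equation}
for all $t\in W$, both signs, and $v\in\{a-\de,a,a+\de\}$. By Lemma~\ref{char}, the means satisfy \eqref{H} with $A/20$ in place of $A/10$. Kolmogorov's inequality on the ranges $|t-a|\le2^j\varrho$, $j\ge0$, then gives
\[
\P(\mathcal H^c\mid I')\le C(\de/\varrho)^3=C\ka^{-1/4}.
\]
The event $\mathcal H$ depends only on $I'$ and the long intervals, so it is independent of $\mathcal N$.

We discard three events:
\begin{itemize}
\item $\{\mathcal N\ge2\}$, of probability at most $C\ka^{7/3}/\la^2$;
\item $\{\mathcal N\ge1\}\cap\mathcal H^c$, of probability at most $C\ka^{7/6-1/4}/\la$;
\item the event that an $\ell_0$-short interval has an endpoint in $[a-2\varrho,a+2\varrho]$, of probability at most $Cn\varrho\ell_0^2\le C\ka^{11/12}/\la$.
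\end{itemize}

Suppose that $F(t_0)>a$. Take $v\in(a,F(t_0))$ as in Lemma~\ref{KT}(a), and put $s:=Q(v)$. Then $s\le t_0$, and $s\in W$ by (G1). Also $F\ge a$ to the right of $s$. It suffices to show that
\begin{equation}\label{goal}
\Lambda^a_+(t)\ge\Lambda^a_+(s)-\ve\qquad\text{for all }t\in W,\ t\ge s.
\end{equation}
If $\mathcal N=0$, this follows from \eqref{kt} and \eqref{br}.

Let $\mathcal N=1$, so that $\mathcal H$ occurs. Apply Lemma~\ref{KT}(b) with $\mathcal V=(a-\de,a)$ and $U=W$. It gives a level $v_1\in\mathcal V$ for which \eqref{kt} holds with $\Gamma=1/(n\de)$. If $Q(v_1)<a-\varrho$, then \eqref{br} and \eqref{H} at the level $a-\de$ yield
\[
-\frac1{n\de}\le S_{\ell_0}([Q(v_1),a))\le-0.4A\varrho^2+\ve.
\]
This is impossible, because $A\varrho^2=4\ka^{1/6}/(n\de)$. Thus $Q(v_1)\ge a-\varrho$. In the same way, $Q(v_2)\le a+\varrho$ for some $v_2\in(a,a+\de)$.

We may take $v<v_2$, and then $|s-a|\le\varrho$. For $t\le a+2\varrho$, no short interval has an endpoint in $[s,t)$, so \eqref{goal} follows as before. For $t>a+2\varrho$, inequality \eqref{H} gives $\Lambda^a_+(t)-\Lambda^a_+(s)\ge1.6A\varrho^2-0.6A\varrho^2>0$.

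The second implication is symmetric. One takes $v\in(F(t_0),a)$, with $v>v_1$ if $\mathcal N=1$, and uses the intervals $[t,Q(v))$.
\end{proof}

\section{A general bound for the infimum of a process with independent increments}\label{general}

The next proposition is an analogue of the theorem of Nagaev \cite{N} and Sakhanenko \cite{S} on random walks between Lipschitz boundaries. Their theorem concerns identically distributed steps. Our increments are not stationary, so we give a direct proof.

\begin{proposition}\label{cross}
There are absolute constants $c,C>0$ with the following property. Let $T\ge1$, $|z|\le T/3$, $0<y_0\le y_1\le c/T$, $\omega>0$ and $\omega\ln(2y_1/y_0)\le c$. On $[0,T]$, let $\xi(u)$ be $\int_0^u\mu$ plus the compensated sum of the jumps of a Poisson process with bounded intensity $\Pi_u(dj)\,du$. Suppose that, for all $u$ and all $y>0$,
\begin{gather*}
\Pi_u(|j|>y_1)=0,\qquad\Pi_u(|j|>y)\le\omega y^{-2},\qquad\int_{[-y_0,0)}j^2\,\Pi_u(dj)\ge\tfrac14,\\
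|\mu(u)-2(u-z)|\le\omega T^2y_1,\qquad\Big|\int j^2\,\Pi_u(dj)-1\Big|\le\omega Ty_1.
\end{gather*}
Then the Kolmogorov distance between $\inf_{[0,T]}\xi$ and $M_z:=\inf_{u\ge0}(B(u)+u^2-2zu)$ is at most
\[
C\big(\omega T^4y_1+Ty_0+e^{-cT^3}\big).
\]
Moreover, $M_z$ has a density bounded by $CT$.
\end{proposition}

\begin{proof}
Let $\phi(u,x)$ be the probability that a Brownian motion with drift $2(s-z)$ at time $s$, started from $x\ge0$ at time $u$, stays positive forever. Then $\phi(0,x)=\P(M_z>-x)$. By the strong Markov property, $\phi$ solves
\[
\phi_u+\tfrac12\phi_{xx}+2(u-z)\phi_x=0\quad(x>0),\qquad\phi(u,0)=0,\qquad0\le\phi\le1.
\]
Rescale space by $T$ and time by $T^2$. Near any point with $0\le u\le T$, the rescaled coefficients and their derivatives are bounded by absolute constants. The local Schauder estimates up to a flat boundary \cite[Chapter~IV]{LSU} then show that $\phi$ is smooth and
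\begin{equation}\label{schauder}
|\partial_x^i\phi(u,x)|\le CT^i\qquad(i=1,2,3;\ 0\le u\le T;\ x\ge0).
\end{equation}
This proves the assertion on the density. Extend $\phi$ to $x<0$ by its Taylor polynomial of degree $2$ in $x$. Then $|\phi(u,x)|\le CT|x|$ for $-y_1\le x\le0$.

Fix $x>0$ and put $\chi:=x+\xi$. Let $\sigma$ be the first time at which $\chi\le0$, or $T$ if there is none. Let $\mathcal O:=\E\max(-\chi(\sigma),0)\le y_1$ be the mean overshoot. Since $\int|j|^3\,\Pi_u(dj)\le3\omega y_1$, Dynkin's formula, Taylor's formula and \eqref{schauder} give
\[
|\E\phi(\sigma,\chi(\sigma))-\phi(0,x)|\le CT\big(T\cdot\omega T^2y_1+T^2\cdot\omega Ty_1+T^3\cdot\omega y_1\big)\le C\omega T^4y_1.
\]
After time $T$ the drift exceeds $T$, so $1-\phi(T,x')\le e^{-2Tx'}$ for $x'\ge0$. Also $\E\xi(T)\ge T^2/4$, so Bernstein's inequality gives $\P(\xi(T)\le T^2/8)\le e^{-cT^3}$. Consequently
\begin{equation}\label{almost}
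|\P(\chi>0\text{ on }[0,T])-\phi(0,x)|\le C\big(\omega T^4y_1+T\mathcal O+e^{-cT^3}\big).
\end{equation}

It remains to bound $\mathcal O$. For $y\in[y_0,y_1]$, let $\mathcal U(y):=\E\int_0^\sigma1\{\chi(u)\le y\}\,du$. Take the concave function $f$ with $f(0)=0$ and $f'(x')=\min(2y,(y-x')_+)$. It satisfies $-2y\max(-x',0)\le f(x')\le y^2/2$.

At points of $(0,y]$, the compensated jumps in $[-y_0,0)$ contribute at most $-1/8$ to the generator applied to $f$, and the drift contributes at most $3Ty\le1/16$. By concavity, all other contributions on $(0,\infty)$ are nonpositive. Dynkin's formula gives $\mathcal U(y)\le8y^2+32y\mathcal O$.

An overshoot exceeding $y_0$ must be caused by a jump of size in $(y/2,y]$ from a position in $(0,y]$, for some $y=2^{-i}y_1\ge y_0$. Summing over these $y$, we get
\[
\mathcal O\le y_0+\sum_yy\cdot4\omega y^{-2}\,\mathcal U(y)\le y_0+C\omega y_1+C\omega\ln(2y_1/y_0)\,\mathcal O.
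\]
For small $c$, this gives $\mathcal O\le C(y_0+\omega y_1)$. Substitute this into \eqref{almost} and use the continuity of $\phi(0,\cdot)$.
\end{proof}

\section{Applying the general bound to the brackets}\label{appl}

The density of $Z$ is $\frac12g_0(z)g_0(-z)$, where $g_0$ has the Fourier transform $2^{1/3}/\mathrm{Ai}(2^{-1/3}is)$; see \cite[Corollary~3.3]{G89}. So $G'$ is an even Schwartz function. Also, by time inversion,
\begin{equation}\label{tail}
1-G(z)\le\P\Big(\sup_{u\ge z}\frac{B(u)}u\ge z\Big)\le e^{-z^3/2},\qquad z>0.
\end{equation}

Let $a=t_0+z\de$ with $|z|\le0.3T$, and condition on $I'$. The processes $\xi(u)$ and $\xi(-u)$, $u\ge0$, that correspond to $\Lambda^a_+$ are independent. By Lemma~\ref{char}, they satisfy the hypotheses of Proposition~\ref{cross} with $\omega=C/\la$ and $y_0=\la^{-2}$, and with $z_+=z-\varsigma_+$ and $-z_+$, respectively, in place of $z$. For large $C_1$, the bound in that proposition is at most $C\ka^{4/3-5/12}/\la=C\ka^{11/12}/\la$.

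Hence $\frac{n\de}2\Xi^a_+$ is within Kolmogorov distance $C\ka^{11/12}/\la$ of $M_{z_+}-\tilde M_{-z_+}$, where $\tilde M$ is built from an independent Brownian motion. This difference has a density bounded by $CT$. It is nonnegative when the minimizer of $B(u)+u^2-2z_+u$ over $\R$ is nonpositive, and that minimizer is distributed as $z_++Z$. Since $n\de\ve\le C\la^{-4/3}$, we obtain
\[
\P(\Xi^a_+\ge-\ve\mid I')\le1-G(z-\varsigma_+)+C\ka^{11/12}/\la.
\]
Now take expectations, using the boundedness of $G'$ and the bound on $\E|\varsigma_+|$. Together with Proposition~\ref{bracket}, this gives
\[
\P(e(t_0)>z\de)\le1-G(z)+C\ka^{11/12}/\la.
\]
The same argument with $\Lambda^a_-$ gives $\P(e(t_0)<z\de)\le G(z)+C\ka^{11/12}/\la$. For $|z|>0.3T$, both inequalities follow from (G1), Proposition~\ref{good} and \eqref{tail}. Since $G$ is continuous,
\begin{equation}\label{main0}
\sup_z\big|\P(e(t_0)\le z\de)-G(z)\big|\le C\ka^{11/12}/\la.
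\end{equation}

\section{Bounding the remainder $\P(\cG^c)$}\label{remainder}

In this section we use the scales
\[
\eta:=r\la^{-2},\qquad\rho:=r\la^6,\qquad\ell_2:=r\la^{20},\qquad b:=r\la^{42},\qquad w:=n^{-\gamma/12}.
\]
``With high probability'' (w.h.p.) means with probability at least $1-Cn^{-2}$. In Subsections \ref{r1} and \ref{r2}, inequality \eqref{dev} is used with $p=C\la$, for at most $n^3$ nonrandom functions restricted to nonrandom windows. So all its instances hold together w.h.p.

\subsection{A rough global bound}\label{r1}

\begin{lemma}\label{rough}
W.h.p., $e\le\rho$ on $(\alpha,\beta-\eta)$ and $e\ge-\rho$ on $(\alpha+\eta,\beta)$.
\end{lemma}

\begin{proof}
The two claims are mirror images of each other, so we prove the first. Suppose that $M:=\sup_{(\alpha,\beta-\eta)}e>\rho$. Pick $x_*\in(\alpha,\beta-\eta)$ with $e(x_*)>M-\eta$. For $v\in\mathcal V:=(F(x_*)-\eta,F(x_*))$, the point $s=Q(v)$ satisfies $s\le x_*$ and $s+M\ge F(s)\ge v$. So $s>x_*-2\eta$.

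Let $\ell:=6\eta$. By \eqref{dev}, at most $C\la$ of the $\ell$-short intervals meet $Q(\mathcal V)$. Lemma~\ref{KT}(b) thus provides an interval $J=[s,x_*+\eta)$ with
\begin{equation}\label{r1a}
\eta\le|J|\le3\eta,\qquad e>M-3\eta\ge\rho/2\ \text{ on }J,\qquad S_\ell(J)\ge-C\la/(n\eta).
\end{equation}
In particular $J\subset(0,1-\rho/2]$.

For $\ell$-long pairs with $x\in J$, we have $1/(F(x)-F(y))\le g(x,y)$, where
\[
g(x,y):=\begin{cases}(x-y)^{-1}+6\eta(x-y)^{-2}&\text{if }\alpha<y<\beta-\eta,\\ 0&\text{if }\beta-\eta\le y<\beta,\\ 1/(x+\rho/4)&\text{if }y=0,\\ -1/(1-x-\rho/4)&\text{if }y=1.\end{cases}
\]
The first case is \eqref{elem}, because $e(y)\le M$. In the second case $y>x$. Put $g:=0$ for short pairs and for $x>1-\rho/2$. Let
\[
k_*(x):=\frac{h_1(x)}{x+\rho/4}+\frac{h_2(x)}{1-x-\rho/4}.
\]
By \eqref{balance}, for $x\le1-\rho/2$,
\[
\int g\,|x-y|\,m(x,dy)\le C\eta\la-\frac\rho4k_*(x),\qquad\int g^2|x-y|\,m(x,dy)\le C(\la+k_*(x)).
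\]
Also $|g|\le C/\eta$. As in \eqref{k}, $k_*(x)\asymp(x+\rho/4)^{-1}+(1-x-\rho/4)^{-1}$. So on a window of length $6\eta$ containing $J$, the function $k_*$ is comparable to a single number $\bar k\ge1$. By \eqref{dev},
\[
S_\ell(J)\le C\eta^2\la-c\rho\eta\bar k+C\la\sqrt{\eta\bar k/n}+C\la/(n\eta)\le r^2\bar k\,(C\la^3-c\la^4).
\]
This contradicts \eqref{r1a}, since $\la/(n\eta)=r^2\la^3$.
\end{proof}

\subsection{The off-diagonal terms}\label{r2}

The terms of the likelihood equation that involve $e$ at distant points are called off-diagonal in \cite{G96,G25}. There they are treated through the integral equations of smooth functional theory; see also \cite{GG}. We use a maximum principle for local averages of $e$.

Let $\te:=e$ on $(\alpha+\eta,\beta-\eta)$ and $\te:=0$ elsewhere. On the event of Lemma~\ref{rough}, $|\te|\le\rho$. Since $F$ is monotone, the variation of $\te$ on any interval of length $\rho$ is then at most $C\rho$. Define
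\[
\cL_\ell f(x):=k(x)f(x)+\int_{|y-x|>\ell}\frac{f(x)-f(y)}{|x-y|}\,h(x,y)\,dy.
\]

\begin{lemma}\label{lin}
W.h.p., for $\ell\in\{\ell_2,q\}$ and all intervals $J$ on which $\Delta\ge w/2$,
\[
\Big|S_\ell(J)-Y_\ell(J)+\int_J\cL_\ell\te\Big|\le C(|J|+r)\eta.
\]
\end{lemma}

\begin{proof}
By additivity we may assume $|J|\le r$. Let $d=x-y$. For $\ell$-long pairs with $x\in J$,
\[
\Big|\frac1{F(x)-F(y)}-\frac1d+\frac{\te(x)-\te(y)}{d^2}\Big|\le\frac{8\rho^2}{|d|^3}+\frac C{|d|}\,1\{y\in(\alpha,\beta),\ \Delta(y)\le\eta\}.
\]
For the exceptional $y$ we used $|d|\ge w/4$ and $|F(x)-F(y)|\ge|d|-2\rho$, which follows from Lemma~\ref{rough}. By \eqref{dev}, the $N$-integral of the right-hand side is at most
\[
Cr\Big(\frac{\rho^2}\ell+\frac{\rho^2}{w^2}+\eta\Big)+\frac{C\la}n\Big(\frac{\rho^2}{\ell^3}+\frac1w\Big)\le Cr\eta.
\]

The $\nu$-integral of $(\te(x)-\te(y))/d^2$ over these pairs is $\int_J\cL_\ell\te$. It remains to bound the $(N-\nu)$-integral. Enclose $J$ in a window $U$ of length $\rho$. Partition the range of $y$ into $\{0\}$, $\{1\}$ and intervals $U'$ with lengths in $[\rho/2,\rho]$. On each piece, $\te$ is a signed mixture of indicators of intervals, with total weight at most $C\rho$. So $U\times U'$ contributes at most $C\rho\|g\|_*$, where $g$ is $d^{-2}$ restricted to the $\ell$-long pairs in $U\times U'$.

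If $g\ne0$, the distance $D$ between $U$ and $U'$ is at least $\ell/2$. Then $\nu(g^2)\le C\rho^2D^{-3}$ and $\|g\|_\infty\le D^{-2}$, so $\|g\|_*\le C\rho D^{-3/2}\sqrt{\la/n}$. The sum over $U'$ is at most $C\sqrt{\la/(n\ell)}$. The pieces $\{0\}$ and $\{1\}$ obey the same bound, because there $|d|\ge w/4$. Finally, $\rho\sqrt{\la/(n\ell_2)}\le r\eta$.
\end{proof}

\begin{lemma}\label{far}
Let $\mathcal K\subset(\alpha,\beta)$ be a fixed compact interval. W.h.p., the inequality in (G2) holds for all intervals $J\subseteq\mathcal K$.
\end{lemma}

\begin{proof}
Let $\bar e(t):=b^{-1}\int_t^{t+b}\te$, a continuous function with $|\bar e|\le\rho$. We first show that
\begin{equation}\label{eq}
|\cL_{\ell_2}\bar e(t)|\le C\eta\,k(t)\qquad\text{if }\Delta(t)\ge w.
\end{equation}
Apply Lemma~\ref{KT}(b), with $U=(\alpha,\beta)$, to the ranges of levels $(t,t+\ell_2)$ and $(t+b,t+b+\ell_2)$. By Lemma~\ref{rough}, $|Q(v)-v|\le\rho$ for these levels. At most $Cn\ell_2^3$ short intervals are counted in each case. We obtain an interval $J$, with endpoints within $2\ell_2$ of $t$ and $t+b$, such that $|S_{\ell_2}(J)|\le C\ell_2^2=Cb\eta$. By \eqref{dev} and \eqref{k},
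\[
|Y_{\ell_2}(J)|\le C\Big(b\ell_2^{1+\gamma}+\sqrt{\frac{\la b(\la+k(t))}n}+\frac\la{n\ell_2}\Big)\le Cb\eta\,k(t).
\]
Near $t$ we have $|\cL_{\ell_2}\te|\le C\rho\la k(t)$, and $\ell_2\rho\la\le b\eta$. So Lemma~\ref{lin} gives
\[
\Big|\frac1b\int_t^{t+b}\cL_{\ell_2}\te\Big|\le C\eta\,k(t).
\]
In $\cL_{\ell_2}\te(x)$, write $y=x+s$, and replace $k(x)$ and $h(x,x+s)$ by $k(t)$ and $h(t,t+s)$. The error is at most $C\rho\,b^\gamma\la/w^2\le\eta$. After this replacement, the average over $x\in[t,t+b]$ is exactly $\cL_{\ell_2}\bar e(t)$. This proves \eqref{eq}.

Next, choose $\sigma\in(0,1/2]$ so small that
\[
2\|h\|_\infty\int_0^1\frac{s^{-\sigma}-1}{1-s}\,ds\le\frac12\inf k.
\]
Let $t$ maximize $\Delta^\sigma|\bar e|$ on $[\alpha,\beta]$. If $\Delta(t)<w$, the maximum is at most $w^\sigma\rho\le\eta$. Otherwise suppose, say, that $\bar e(t)\ge0$. Then
\[
\bar e(t)-\bar e(y)\ge-\bar e(t)\big((\Delta(t)/\Delta(y))^\sigma-1\big)_+\qquad\text{and}\qquad|t-y|\ge\Delta(t)-\Delta(y).
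\]
Hence $\cL_{\ell_2}\bar e(t)\ge k(t)\bar e(t)/2$, and \eqref{eq} gives $\bar e(t)\le C\eta$. In both cases,
\[
|\bar e|\le C\eta\Delta^{-\sigma}\quad\text{on }(\alpha,\beta).
\]

Finally, for $x\in\mathcal K$, let $\varphi(y):=1\{|y-x|>q\}\,h(x,y)/|x-y|$. Then $|\int\varphi\bar e|\le C\eta\la$, and
\[
\Big|\int\varphi\,(\te-\bar e)\Big|\le\rho\sup_{0\le s\le b}\int|\varphi(y)-\varphi(y-s)|\,dy\le C\rho\Big(\frac bq+b^\gamma\la\Big)\le C\eta.
\]
Thus $\cL_q\te(x)=A_q(x)e(x)+O(\eta\la)$. Since $\eta\la=r/\la$, the claim follows from Lemma~\ref{lin} with $\ell=q$.
\end{proof}

\subsection{A sharp local bound}

\begin{lemma}\label{sharp}
Let $\mathcal K\subset(\alpha,\beta)$ be a fixed compact interval on which $h(x,x)>0$. Let $\ka\le p\le\la$, and let $V\subseteq\mathcal K$ be a nonrandom interval with $|V|\le8re^{50p}$. Then, with $\theta:=(p/(n\la))^{1/3}$,
\[
\P\Big(\sup_V|e|>C\theta\Big)\le Ce^{-2p}.
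\]
\end{lemma}

\begin{proof}
Cover the $2r\la^{57}$-neighborhood of $V$ by at most $Ce^{58p}$ overlapping windows of length $10\theta$. Apply \eqref{three} to each of them, with $\ell:=10\theta$ and with $60p$ in place of $p$. Note that $p/n=\la\theta^3$. So, with probability at least $1-Ce^{-2p}$, every interval $J$ of length at most $5\theta$ in that neighborhood satisfies
\begin{equation}\label{s1}
|Y_\ell(J)|+\theta H_\ell(J)\le C\la\theta^2
\end{equation}
and meets at most $Cn\la\theta^3$ of the $\ell$-short intervals. We also assume the conclusions of Lemmas \ref{rough} and \ref{far}, the latter for a slightly larger compact interval.

Let $M$ be the supremum of $e(x)-\theta\dist(x,V)/q$ over $(\alpha+\eta,\beta-\eta)$. Suppose that $M>3\theta$, and choose $x_*$ at which this function exceeds $M-\theta$. Then $\dist(x_*,V)\le\rho q/\theta\le r\la^{57}$. With $e_*:=e(x_*)$, we have $e_*>M-\theta$ and
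\[
e(y)\le e_*+3\theta\qquad\text{for }|y-x_*|\le2q.
\]
In particular $F(x_*-4\theta)\le F(x_*)-\theta$.

Apply Lemma~\ref{KT}(b) to the levels in $(F(x_*)-\theta,F(x_*))$. It gives an interval $J=[s,x_*+\theta)$ with
\[
\theta\le|J|\le5\theta,\qquad e\ge e_*-2\theta\ \text{ on }J,\qquad S_\ell(J)\ge-C\la\theta^2.
\]
For $x\in J$ and $|x-y|\le q$, we have $e(x)-e(y)\ge-5\theta$. Use \eqref{elem} for the pairs with $\ell<|x-y|\le q$, and Lemma~\ref{far} for the longer pairs. Since $A_q\ge c\la$ on $J$, we get from \eqref{s1}
\[
-C\la\theta^2\le Y_\ell(J)+10\theta H_\ell(J)-\int_JA_qe+\frac{Cr^2}\la\le C\la\theta^2-c\la\theta(e_*-2\theta).
\]
Hence $e_*\le C\theta$, and so $\sup_Ve\le M\le C\theta$. The lower bound is symmetric.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{good}]
For large $C_1$, (G1) follows from Lemma~\ref{sharp} with $p=\ka$ and $V=V_4$. Property (G2) is Lemma~\ref{far}.

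For (G3), use \eqref{three} with $\ell:=4\vt$ and $p=60\ka$, on at most $\la^{51}$ windows of lengths of the orders $\vt$ and $\ell_1$. Given $[t,t+\ell_1]\subseteq V_2$, apply Lemma~\ref{KT}(b) to the levels in $(t,t+\vt)$ and in $(t+\ell_1,t+\ell_1+\vt)$. This gives an interval $J$, with endpoints within $2\vt$ of $t$ and $t+\ell_1$, such that $|S_\ell(J)|\le C\la\vt^2$. By \eqref{three},
\[
|Y_\ell(J)|+\vt H_\ell(J)\le C\la\de^2\ka^{5/2}.
\]
Since $A_q=A+O(\ka)$ on $V_3$, \eqref{crude} and (G1) give
\[
\Big|\int_t^{t+\ell_1}e\Big|\le C\de^2\ka^{5/2}\le\ell_1\de/\ka.\qedhere
\]
\end{proof}

\section{Conclusion}\label{concl}

We return to the original time scale and collect the results.

\begin{theorem}\label{main}
Suppose that conditions (I)--(III) hold. Let $\hat F_n$ be any MLE, and let $Z_n$ be as in \eqref{Zn}. There is a constant $C$, not depending on $n$ or $z$, such that the following hold for all $n\ge16$ and all real $z$.
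\begin{enumerate}[(a)]
\item One has
\[
\Big|\P(Z_n\le z)-G(z)-\frac{\ln\ln n}{3\ln n}\,zG'(z)\Big|\le C\,\frac{(\ln\ln n)^{11/12}}{\ln n}.
\]
Consequently, as $n\to\infty$,
\[
\sup_z|\P(Z_n\le z)-G(z)|\sim c_*\frac{\ln\ln n}{\ln n},\qquad\text{where }c_*:=\tfrac13\max_zzG'(z)>0.
\]
If $\ln n$ in the definition of $Z_n$ is replaced by $\ln(n\ln n)$, the Kolmogorov distance to $G$ is at most $C(\ln\ln n)^{11/12}/\ln n$.
\item One has the nonuniform bound
\[
|\P(Z_n\le z)-G(z)|\le\frac{C(\ln\ln n)^2}{(1+|z|^3)\ln n}.
\]
\item For each compact interval $\mathcal K\subset(\alpha,\beta)$ on which $h(t,t)>0$, with $C$ depending also on $\mathcal K$,
\[
\P\Big(\sup_{\mathcal K}|\hat F_n-F_0|>Cn^{-1/3}\Big)\le Cn^{-2}.
\]
\end{enumerate}
\end{theorem}

\begin{proof}
It suffices to consider large $n$. By \eqref{A},
\[
\frac{e(t_0)}\de=Z_n\Big(\frac{3A}{2h_0\la}\Big)^{1/3}=Z_n\Big(1+\frac\ka{3\la}+O\Big(\frac{\ln\ka}\la\Big)\Big),
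\]
where the last factor is nonrandom. Since $zG'(z)$ and $z^2G''(z)$ are bounded, (a) follows from \eqref{main0} and Taylor's formula. Part (c) is Lemma~\ref{sharp} with $p=\la$.

For (b), let $C_2$ be a large constant. If $|z|\le C_2\ka^{1/3}$, then (b) follows from (a). Otherwise apply Lemma~\ref{sharp} with $V=\{t_0\}$ and $p=\min(\la,|z/C_2|^3)$. This gives $\P(|Z_n|\ge|z|)\le Ce^{-2p}$. The right-hand side is at most $C/(\la|z|^3)$ as long as $|z|^3\le h_0n\la$, and for larger $|z|$ the probability is zero. By \eqref{tail}, the tails of $G$ obey the same bound.
\end{proof}

The leading term in (a) has a simple origin. The local information about $F_0(t_0)$ is proportional to the logarithm of the reciprocal of the estimator's own resolution. That resolution is of order $(n\ln n)^{-1/3}$, while the normalization in \eqref{Zn} treats it as $n^{-1/3}$. Several other effects have absolute size $\ln\ln n/\ln n$ or more, and the proof shows that they cancel to this order. This is why the brackets in Section~\ref{bracketing} use $\psi_\pm$ instead of the bounds $\pm\vt$.

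The slow rate is consistent with the simulations quoted in Section~\ref{intro}. The ratio $\ln\ln n/\ln n$ equals $0.28$ at $n=10^3$ and $0.24$ at $n=10^4$, and it falls to half of the latter value only near $n=10^{12}$. Since our constants are not explicit, the theorem does not give numerical guarantees at such sample sizes.

\begin{remark}
The bounds in \cite{HK} concern an explicit estimator and hold up to logarithmic factors. Theorem~\ref{main}(a) concerns an implicit one and determines the Kolmogorov distance up to a factor $1+o(1)$. Part (c) removes the factor $(\ln n)^{1/6}$ from the $L_2$ rate of \cite{GG} on the intervals $\mathcal K$, and does so in the supremum norm. Our global smoothness conditions are of the same kind as those in \cite{GG}. They are stronger than the local continuity conditions under which the toy estimator is treated in \cite{GW}.
\end{remark}

\begin{remark}
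We do not claim that the exponent $11/12$ in (a), or the factor $(\ln\ln n)^2$ in (b), is best possible. We have also not identified the term of order $1/\ln n$. The bounded part of $A$ in Section~\ref{setting} depends on the whole design, for instance through $k(t_0)$, which can be large near the ends of the inspection interval. It is plausible that this accounts for the shape of the variance curves in \cite{G25}, but that is not proved here.
\end{remark}

\end{document}
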